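# Fixed points of Mandelbrot's continuous star equation, and freezing beyond the Gaussian case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the stationary, finite-range random measures on $\mathbb R^d$ that solve the continuous star equation, with no moment assumption on the solution. Under mild conditions on the weight field, which need not be Gaussian or infinitely divisible, every solution is a subcritical chaos, a critical chaos, or a stable random measure directed by one of these. For Gaussian weights with Hölder covariance this proves a conjecture of Duplantier, Rhodes, Sheffield and Vargas. In the same generality we construct the critical chaos and prove the Seneta–Heyde and freezing limit theorems. These give the critical and supercritical limits of log-infinitely divisible cascades, stated as conjectures by Barral and Jin.

## 1. Introduction

### 1.1 Previous work

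Mandelbrot's cascades on a tree are well understood. Durrett and Liggett [14] found all nonnegative solutions of the cascade equation; see also [4, 5]. There are four types: subcritical, critical, and a stable subordination of either. Degenerate cascades converge to such solutions after renormalisation [2, 9, 21].

Barral and Jin [6, Introduction] record the conjecture that the same picture holds for grid-free log-infinitely divisible cascades. For lognormal weights, Duplantier, Rhodes, Sheffield and Vargas [12, §4.1] conjectured that the four types exhaust the short-range solutions of the continuous star equation. The best results I know of are the following.

* **Classification.** Allez, Rhodes and Vargas [3] treat Gaussian weights, and Rhodes, Sohier and Vargas [23] treat infinitely divisible weights. They allow long-range dependence, but assume that the solution has a moment of order $1+\delta$. This excludes three of the four types. In the Gaussian case those three were constructed in [7, 12], with uniqueness left open.
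* **Critical chaos.** The Gaussian case is in [12, 13, 8]. Non-Gaussian results concern particular models, such as Brownian chaos [16] or fields that can be coupled to a Gaussian one [15]. The paper [15] also announces work of Kim and Kriechbaum on critical chaos for sums of independent increments. I have not seen that work, and it may overlap with Theorem 1.
* **Freezing.** For continuous cascades, the supercritical limit is known for Gaussian fields, by Madaule, Rhodes and Vargas [22] and Bertacco and Hairer [10].

### 1.2 Setting

Random measures are nonnegative Radon measures on $\mathbb R^d$, with the vague topology. Put $\square=[0,1)^d$. A field or measure has *range $R$* if its restrictions to any two sets at distance at least $R$ are independent. We always take $R$ to be an integer, large enough that this also holds for small neighbourhoods of the two sets.

Fix $b>1$. Let $\omega$ be a stationary, separable, measurable, locally bounded real field on $\mathbb R^d$, with $\omega(0)$ non-constant. We assume that for some $p,\eta_0>0$,

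$$
\mathbb E\sup_{|x|<1}e^{p\omega(x)}<\infty,\qquad
\mathbb E\Big[1\wedge\sup_{|x|<\delta}|\omega(x)-\omega(0)|\Big]\le C\delta^{\eta_0}\quad(\delta>0).\tag{H}
$$

Jumps and heavy negative tails are allowed. We call $\omega$ *non-lattice* if the law of $\omega(0)$ is not carried by an arithmetic progression.

For a random measure $M$ independent of $\omega$, put

$$TM(f)=\int f(y/b)\,e^{\omega(y/b)}\,M(dy).$$

The *star equation* is $TM\overset{\rm law}=M$. We impose it at the single ratio $b$.

Let $\omega_1,\omega_2,\dots$ be independent copies of $\omega$. Put $\mathcal F_n=\sigma(\omega_1,\dots,\omega_n)$ and

$$X_n(x)=\sum_{i=1}^n\omega_i(b^{i-1}x),\qquad \kappa(\theta)=\log\big(b^d\,\mathbb E e^{\theta\omega(0)}\big).$$

Thus $T^nM(f)=M\big((fe^{X_n})(b^{-n}\cdot)\big)$. The function $\kappa(\theta)-\theta\kappa'(\theta)$ is strictly decreasing on $(0,p)$ and positive near $0$. Call $\theta\in(0,p)$ *subcritical* if it is positive at $\theta$, and *critical* if it vanishes there. Given such a $\theta$, define

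$$V_n=n\kappa(\theta)-\theta X_n,\qquad W_n(dx)=b^{nd}e^{-V_n(x)}dx,\qquad \sigma^2=\theta^2\kappa''(\theta),\qquad c_*=\sqrt{2/(\pi\sigma^2)}.$$

### 1.3 Results

**Theorem 1 (chaos measures).** *Let $\omega$ have finite range and let $\theta$ be subcritical or critical. There is an atomless random measure $\mu_\theta$ of full support such that, for each bounded Borel $f$ with compact support:*

1. *if $\theta$ is subcritical, $W_n(f)\to\mu_\theta(f)$ a.s. and in $L^1$;*
2. *if $\theta$ is critical, $W_n(V_nf)\to\mu_\theta(f)$ a.s., and $\sqrt n\,W_n(f)\to c_*\mu_\theta(f)$ in probability.*

Part 1 is classical in substance. The main result is the next one.

**Theorem 2 (classification).** *Assume (H) with $p>1$. Let $M$ be a stationary random measure of finite range, not a.s. zero, with $TM\overset{\rm law}=M$. Then:*

1. *$\omega$ has finite range and $\kappa$ has a zero in $(0,1]$. Its smallest zero $\alpha$ is subcritical or critical.*
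2. *If $\alpha=1$ or $\omega$ is non-lattice, there is $c\in(0,\infty)$ such that*
$$\mathbb E e^{-M(f)}=\mathbb E\exp\big(-c\,\mu_\alpha(f^\alpha)\big)\qquad\text{for all Borel } f\ge0.\tag{1.1}$$

*Conversely, whenever the conclusions of part 1 hold, (1.1) defines a stationary finite-range solution for every $c>0$.*

For $\alpha=1$, (1.1) says that $M$ has the law of $c\mu_1$. For $\alpha<1$, it says that $M$ has the law of $\sum z_i\delta_{x_i}$, where, given $\mu_\alpha$, the points $(x_i,z_i)$ are Poisson with intensity proportional to $\mu_\alpha(dx)z^{-1-\alpha}dz$.

A non-degenerate stationary Gaussian field with Hölder covariance is non-lattice and satisfies (H) for every $p$, by the Dudley and Fernique bounds. In the notation of [12], the inequality $\kappa'(\alpha)\le0$ reads $\gamma^2\le2d$, and (1.1) is the list of four cases in [12, §4.1]. So Theorem 2 proves that conjecture for Hölder covariances, with solutions understood to be stationary as in [3, 23]. This includes the $C^1$ kernels for which [12] constructs the critical measure.

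**Theorem 3 (freezing).** *Let $\omega$ be non-lattice and of finite range, let $\theta$ be critical, and let $\beta>1$. Then*

$$M_n(dx)=n^{3\beta/2}\,b^{nd}e^{-\beta V_n(x)}dx$$

*converges in law to a measure $M$ with $\mathbb Ee^{-M(f)}=\mathbb E\exp(-c\,\mu_\theta(f^{1/\beta}))$, for some $c\in(0,\infty)$.*

No moment of $e^\omega$ of order $\beta\theta$ is required.

For the application, let $\nu_t(dx)=e^{\Pi_t(x)}dx$ be the exact scaling log-infinitely divisible cascade on $[0,1]$ of [6], cut off at scale $e^{-t}$. Let $\varphi(q)=\psi(-iq)-(q-1)$ be its structure function, where $\psi$ is the Lévy exponent of the noise. By [6], $\nu_t$ has a nonzero limit if and only if $\varphi'(1^-)<0$.

**Corollary 4.**

1. *Suppose $\varphi(p)<\infty$ for some $p>1$, and $\varphi'(1)=0$. Then $(n-\Pi_n)\nu_n$ converges a.s. to an atomless measure $\widetilde\nu$ of full support. Moreover $\sqrt t\,\nu_t\to\sqrt{2/(\pi\varphi''(1))}\,\widetilde\nu$ in probability as $t\to\infty$.*
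2. *Suppose $\varphi'(1^-)>0$ and the noise is non-lattice. Let $\theta\in(0,1)$ solve $\theta\varphi'(\theta)=\varphi(\theta)$. Then $t^{3/(2\theta)}e^{-t\varphi(\theta)/\theta}\nu_t$ converges in law to a measure with Laplace functional $\mathbb E\exp(-c\,\widetilde\nu(f^\theta))$. Here $0<c<\infty$, and $\widetilde\nu$ is the measure of part 1 for $\theta$ times the noise, renormalised.*

I do not treat lattice weights when $\alpha<1$, where periodic solutions already occur on trees. Nor do I treat Gaussian covariances that are merely continuous.

### 1.4 Method

On a tree, the Laplace transform of a solution satisfies a closed equation. Here it does not, and without Gaussianity we have no comparison inequality either. Two results take their place.

* Proposition 4.1 shows that any limit of $T^nN_n$ has the form (1.1), provided the measures $N_n$ obey a one-sided tail bound.
* Proposition 5.4 shows that every fixed point obeys that bound. Its proof selects, across many scales, regions carrying exactly independent copies of the solution.

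Several ideas are borrowed. The change of measure comes from Kahane–Peyrière [17] and Lyons [20], and the truncated martingale from Biggins–Kyprianou [11]. The use of conditional first moments for Seneta–Heyde norming follows Boutaud–Maillard [25] and Lacoin [19]. Proving an a priori bound before identifying the fixed point is the strategy of Alsmeyer–Mallein [5] on trees. Section 6 uses barrier and localisation arguments in the style of Aïdékon [1], and a factorisation of Chen–Stein type.

## 2. Preliminaries

In Sections 2–4, $\omega$ has range $R$ and $\theta$ is subcritical or critical. Set $\iota=0$ in the first case and $\iota=1$ in the second. Put

$$\ell(v)=e^{-v}(1+v_+)^\iota,\qquad \zeta=1/24 .$$

The function $\ell$ is nonincreasing, and $\ell(u+v)\le\ell(u)\ell(v)$. An *$n$-cell* is a cube $x+b^{-n}\square$ with $x\in b^{-n}\mathbb Z^d$. The letter $\Lambda$ denotes a bounded cube. Constants $C,c>0$ may depend on fixed parameters such as $\Lambda$.

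The *layers* $v_i=V_i-V_{i-1}$ are independent, and $v_i$ has range $Rb^{1-i}$. Let $\mathbf P^x$ have density $b^{nd}e^{-V_n(x)}$ on $\mathcal F_n$; we often omit $x$. Under $\mathbf P^x$ the layers remain independent. The sequence $S_n=V_n(x)$ is then a random walk whose steps have mean $\kappa(\theta)-\theta\kappa'(\theta)$, variance $\sigma^2$, and two-sided exponential moments. We write $\mathbf P_u$ for this walk started at $u$.

### 2.1 Random walks

In the critical case let $\tau=\min\{n:S_n<0\}$, and put $h(u)=u-\mathbf E_uS_\tau$ for $u\ge0$. We use the following known facts, collected in [2, §2] and [1, §2].

The function $h$ is nondecreasing, $h(0)>0$, and $u\le h(u)\le u+C$. The process $h(S_n)1_{\{\tau>n\}}$ is a martingale. For $u,v\ge0$,

$$
\mathbf P_u(\tau>n)\le \frac{C(1+u)}{(1+n)^{1/2}},\qquad
\mathbf P_u(\tau>n,\ S_n\le v)\le \frac{C(1+u)(1+v)^2}{(1+n)^{3/2}}.\tag{2.1}
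$$

If $\mathcal R$ has density $xe^{-x^2/2}$ on $\mathbb R_+$ and $F$ is bounded and continuous, then

$$\sqrt n\,\mathbf E_u\big[F(S_n/\sigma\sqrt n);\tau>n\big]\to c_*h(u)\,\mathbf EF(\mathcal R).\tag{2.2}$$

Finally, suppose the walk is non-lattice and $k_n/n\to1/2$. Let $F\ge0$ be a.e. continuous on $\mathbb R_+$, with $F(v)\le Ce^{-cv}$. By [1, Lemma 2.3],

$$n^{3/2}\,\mathbf E_0\Big[F(S_n-y);\ \tau>n,\ \min_{k_n\le i\le n}S_i\ge y\Big]\to c(F)\tag{2.3}$$

uniformly for $0\le y\le n^{1/3}$. The limit is finite, and it is positive if $\int F>0$.

**Lemma 2.1.** *In the critical case, for $u,v\ge0$ and $y\in\mathbb R$,*

$$\mathbf P_u\big(\tau>n,\ S_i\ge y-(n-i)^\zeta\ \forall i\le n,\ S_n\le y+v\big)\le \frac{C(1+u)(1+v)^3}{(1+n)^{3/2}}.$$

*Proof.* Decompose at the time $j$ of the minimum, and reverse time before $j$. By (2.1),

$$\mathbf P_0(S_i\ge-v-i^\zeta\ \forall i\le n)\le C\sum_{j=0}^n\frac{(1+v+j^\zeta)^2}{(1+j)^{3/2}(1+n-j)^{1/2}}\le\frac{C(1+v)^2}{(1+n)^{1/2}}.$$

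The same bound holds for $-S$.

Now cut the walk into three nearly equal parts. Survival in the first part costs $C(1+u)n^{-1/2}$. The last part, reversed, costs $C(1+v)^2n^{-1/2}$. Given both, the middle increment must lie in an interval of length $v$. By the concentration function inequality this has probability at most $C(1+v)n^{-1/2}$. ∎

**Lemma 2.2.** *Let $G_n:\mathbb R\to[0,\infty)$ satisfy $G_n(v)\le C(1+v_+)^\iota$ and $G_n(v')\le e^{C|v-v'|}G_n(v)$. Suppose the walk is non-lattice or every $G_n$ is nondecreasing. Then there is a bounded sequence $\lambda_n\ge0$ such that, for all fixed $u\ge0$, $t\in\mathbb R$ and $j\ge0$,*

$$
\begin{aligned}
\mathbf E_0[G_n(S_{n-j}+t)]-\lambda_n&\to0&&\text{(subcritical case)},\\
\mathbf E_u[G_n(S_{n-j}+t);\tau>n-j]-\lambda_nh(u)&\to0&&\text{(critical case)}.
\end{aligned}
$$

*Proof.* Let $\mathcal N_m$ be Gaussian with the mean and variance of $S_m$. For fixed $K$,

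$$\mathbf E_0G(S_m)-\mathbf EG(\mathcal N_m)\to0\tag{2.4}$$

uniformly over nondecreasing $G$ with values in $[0,K]$, by the central limit theorem. In the non-lattice case, (2.4) also holds uniformly over $K$-Lipschitz $G$ with values in $[0,K]$. To see this, approximate $G$ by a function constant on intervals of a small fixed length, and use Stone's local limit theorem [24].

In the subcritical case take $\lambda_n=\mathbf EG_n(\mathcal N_n)$. This works because the total variation distance between $\mathcal N_{n-j}+t$ and $\mathcal N_n$ tends to zero.

In the critical case take $\lambda_n=c_*n^{-1/2}\mathbf EG_n(\sigma\sqrt n\,\mathcal R)$, and put $N=n-j$. We have $\mathbf E_u[S_N^2;\tau>N]\le u^2+\sigma^2\mathbf E_u[\tau\wedge N]=O(\sqrt N)$. So replacing $G_n/\sqrt n$ by $\widetilde G_n=K\wedge(G_n/\sqrt n)$ changes both terms by $O(1/K)$.

Let $m=\lfloor\eta n\rfloor$. By (2.2), dropping the killing in the last $m$ steps costs $O(K\eta)+o(1)$. By (2.4), we may then replace those steps by a Gaussian. With $\mathcal N$ an independent standard normal variable, the functions

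$$w\mapsto\mathbf E\,\widetilde G_n\big(\sigma\sqrt n(w+\sqrt\eta\,\mathcal N)\big)$$

are bounded and Lipschitz, uniformly in $n$. Hence (2.2) reduces the first term to

$$\frac{c_*h(u)}{\sqrt{1-\eta}}\,\mathbf E\,\widetilde G_n\Big(\sigma\sqrt n\big(\sqrt{1-\eta}\,\mathcal R+\sqrt\eta\,\mathcal N\big)\Big)+o(1).$$

As $\eta\to0$, the law of $\sqrt{1-\eta}\,\mathcal R+\sqrt\eta\,\mathcal N$ tends to that of $\mathcal R$ in total variation. Let $n\to\infty$, then $\eta\to0$, then $K\to\infty$. ∎

### 2.2 Oscillations

Fix $\rho>0$. Given $x$ and $n$, let $B=B(x,\rho b^{-n})$. For $1\le q,r\le n$ put

$$o_{n,q}=\sup_B|v_{n+1-q}-v_{n+1-q}(x)|,\qquad U_{n,r}=\sum_{q=1}^r\inf_Bv_{n+1-q}.$$

Let $\underline V_n=U_{n,n}\le\inf_BV_n$ and $O_n=V_n(x)-\underline V_n\ge0$. By (H) and Hölder's inequality,

$$\mathbb P(o_{n,q}>q^{-2})+\mathbf P(o_{n,q}>q^{-2})\le Ce^{-cq}.\tag{2.5}$$

Let $r_n$ be the largest $q$ with $o_{n,q}>q^{-2}$, and let $r_n=1$ if there is none. Then

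$$r_n\le r\quad\Longrightarrow\quad |V_j(y)-V_j(x)|\le1/r\quad\text{for all } y\in B,\ j\le n-r.\tag{2.6}$$

**Lemma 2.3.** *The following holds for all small $\delta>0$. Let $\chi>0$ be nonincreasing, with $\chi(v+u)\le C\chi(v)(e^{-(1-\delta)u}+e^{-(1+\delta)u})$. Then for $1\le r\le n$ and $G\in\mathcal F_{n-r}$,*

$$b^{nd}\,\mathbb E[\chi(\underline V_n);G,\ r_n=r]\le Ce^{-cr}\,\mathbf E[e^{S_{n-r}}\chi(S_{n-r});G].$$

*In particular, $\mathbf Ee^{O_n}=b^{nd}\mathbb Ee^{-\underline V_n}\le C$.*

*Proof.* Let $\Gamma=\{o_{n,r}>r^{-2}\}$ if $r>1$, and let $\Gamma$ be the sure event if $r=1$. On $\{r_n=r\}$, the event $\Gamma$ holds and $\underline V_n\ge V_{n-r}(x)+U_{n,r}-1$. The pair $(U_{n,r},\Gamma)$ is independent of $\mathcal F_{n-r}$. So it suffices to show that

$$b^{rd}\,\mathbb E[e^{-sU_{n,r}};\Gamma]\le Ce^{-cr}\qquad\text{for } s=1\pm\delta.$$

The left side is a product over $q=1,\dots,r$. By Hölder's inequality and (2.5), the factor $q=r$ is at most $Ce^{-3cr}$, with $c$ independent of small $\delta$. Each other factor is finite and depends only on $q$. By dominated convergence it tends to $e^{\kappa(s\theta)-s\kappa(\theta)}$ as $q\to\infty$. For small $\delta$ this limit is below $e^c$, so the product of these factors is at most $Ce^{2cr}$. ∎

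Fix $a\ge0$. In the critical case put

$$E_n(x)=\{V_j(x)\ge-a\ \ \forall j\le n\},\qquad h_a(v)=h(a+v).$$

In the subcritical case let $E_n(x)$ be the sure event, and let $h_a=1$. Let $\Omega_a=\Omega_a(\Lambda)$ be the event that $E_n(x)$ holds for all $n$ and all $x\in\Lambda$.

**Lemma 2.4.** *We have $\mathbb P(\Omega_a^c)\le C(1+a)e^{-a}$, with $C$ independent of $a$. Also $\inf_\Lambda V_n\to\infty$ in probability.*

*Proof.* Cover $\Lambda$ by $Cb^{nd}$ balls of radius $b^{-n}$ centred in $\Lambda$. Apply Lemma 2.3 with $\chi(v)=e^{-(1+\delta)(v+a)}$:

$$\mathbb E\Big[\sup_\Lambda\chi(V_n);\ E_{n-1}(x)\ \forall x\in\Lambda\Big]\le Ce^{-a}\sum_{r=1}^ne^{-cr}\,\mathbf E[e^{-\delta(S_{n-r}+a)};E_{n-r}].$$

In the critical case the right side is at most $C(1+a)e^{-a}n^{-3/2}$, by (2.1). It bounds the probability that the barrier is first crossed at time $n$, and both claims follow. In the subcritical case the right side decays exponentially in $n$ for small $\delta$. ∎

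## 3. Proof of Theorem 1

Consider the nonnegative martingale

$$Z_n(dx)=Z^a_n(dx)=h_a(V_n(x))1_{E_n(x)}W_n(dx)=:z_n(x)\,dx .$$

Let $\widehat{\mathbf P}^x$ have density $z_n(x)/h_a(0)$ on $\mathcal F_n$. Constants may now depend on $a$. By (2.1) in the critical case, and by Chernoff's bound otherwise,

$$\widehat{\mathbf P}(S_j\le2j^\zeta)\le Cj^{-5/4}.\tag{3.1}$$

We will use the annuli $\mathcal A_j=\{y:Rb^{-j}\le|y-x|<Rb^{1-j}\}$.

**Lemma 3.1.** *The sequence $Z_n(\Lambda)$ is uniformly integrable. For all $\rho,\eta>0$,*

$$\lim_{k\to\infty}\sup_{n>k}\ \mathbb E\int_\Lambda1_{\{Z_n(B(x,\rho b^{-k}))>\eta\}}Z_n(dx)=0.\tag{3.2}$$

*Proof.* The layers $i>j$ on $\mathcal A_j$ are independent of their values at $x$. Hence $\widehat{\mathbf E}^x[Z_n(\mathcal A_j)\mid\mathcal F_j]=Z_j(\mathcal A_j)$ for $j\le n$. Also

$$Z_j(B(x,Rb^{1-j}))\le C\ell(S_j-O_j),$$

where $O_j$ is defined with radius parameter $bR$. Split $B(x,Rb^{-k})$ into the annuli $\mathcal A_j$ with $k<j<n$ and the ball $B(x,Rb^{1-n})$. Jensen's inequality gives, for $\lambda>0$,

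$$\widehat{\mathbf E}^x\big[1\wedge\lambda Z_n(B(x,Rb^{-k}))\big]\le\sum_{j>k}e_j(\lambda),\qquad e_j(\lambda)=\widehat{\mathbf E}\big[1\wedge C\lambda\ell(S_j-O_j)\big].$$

By Cauchy–Schwarz and Lemma 2.3, $\widehat{\mathbf P}(O_j>j^\zeta)\le C\sqrt j\,e^{-j^\zeta/2}$. Together with (3.1), this gives $\sum_je_j(1)<\infty$, which proves (3.2).

Next, $\widehat{\mathbf E}^xZ_n(\Lambda\setminus B(x,R))\le C$ by independence. Therefore

$$\mathbb E\big[Z_n(\Lambda)\,(1\wedge\lambda Z_n(\Lambda))\big]\le C\lambda+C\sum_je_j(\lambda).$$

The right side tends to $0$ as $\lambda\to0$, by dominated convergence. This is uniform integrability. ∎

**Lemma 3.2 (averaging).** *Let $\nu$ be a random measure on $\Lambda$ which, given $\mathcal F_k$, has range $\rho b^{-k}$. Suppose that for some $n>k$ and every $k$-cell $Q$ we have $\nu(Q)\le KZ_n(Q^+)$, where $Q^+$ is the $b^{-k}$-neighbourhood of $Q$. Then*

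$$\mathbb E\big|\nu(\Lambda)-\mathbb E[\nu(\Lambda)\mid\mathcal F_k]\big|\le\varepsilon_k,$$

*where $\varepsilon_k\to0$, and $\varepsilon_k$ depends on $\Lambda,\rho,K,a$ but not on $\nu$ or $n$.*

*Proof.* Write $\nu(Q)=\nu(Q)\wedge\eta+(\nu(Q)-\eta)_+$. Given $\mathcal F_k$, each $\nu(Q)$ is independent of all but boundedly many of the others. So the conditional variance of $\sum_Q\nu(Q)\wedge\eta$ has mean at most $C\eta\,\mathbb E\nu(\Lambda)\le C\eta$. By (3.2), $\mathbb E\sum_Q(\nu(Q)-\eta)_+\to0$ as $k\to\infty$, uniformly in $\nu$ and $n$. Now let $\eta\to0$. ∎

**Construction of $\mu_\theta$.** By martingale convergence and Lemma 3.1, $Z^a_n$ converges vaguely a.s. to a measure $Z^a$ with $\mathbb E[Z^a(f)\mid\mathcal F_n]=Z^a_n(f)$. This identity extends from continuous to bounded Borel $f$ with compact support. So $Z_n^a(f)\to Z^a(f)$ a.s. and in $L^1$ for each such $f$. By (3.2) and Fatou's lemma, $Z^a$ has no atoms. In the subcritical case put $\mu_\theta=Z^a$.

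In the critical case, $\mathbb E[W_n(\Lambda);\Omega_a]\le|\Lambda|\mathbf P(E_n)\to0$. So the nonnegative martingale $W_n(\Lambda)$ tends to $0$ a.s. For $f$ supported in $\Lambda$, on $\Omega_a$ we have

$$|Z^a_n(f)-W_n(V_nf)|\le(a+C)W_n(|f|).$$

Hence the increasing limit $\mu_\theta=\lim_{a\to\infty}Z^a$ equals $Z^a$ on $\Lambda$ whenever $\Omega_a$ holds, and $W_n(V_nf)\to\mu_\theta(f)$ a.s.

In both cases, conditioning on $\mathcal F_k$ gives

$$\mu_\theta(f)=\mu_\theta'\big((fe^{-V_k})(b^{-k}\cdot)\big),\tag{3.3}$$

where $\mu'_\theta$ is the copy built from $\omega_{k+1},\omega_{k+2},\dots$. So $\{\mu_\theta(\Lambda)>0\}$ is a tail event. It has positive probability because $\mathbb EZ^a(\Lambda)>0$. Thus $\mu_\theta$ has full support a.s.

**Seneta–Heyde norming.** Let $\theta$ be critical and $f\ge0$. Consider the measure $\sqrt n\,f1_{E_n}W_n$. Its part on $\{V_n+a<\eta\sqrt n\}$ has mean mass at most $C\eta^2+o(1)$, by (2.1). The rest is at most $\eta^{-1}\|f\|_\infty Z_n$, so Lemma 3.2 applies to it.

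Hence, as $n\to\infty$ and then $k\to\infty$, the total mass is close in $L^1$ to its conditional mean

$$\int f(x)1_{E_k(x)}\sqrt n\,\mathbf P_{V_k(x)+a}(\tau>n-k)\,W_k(dx).$$

By (2.1) and (2.2), this tends to $c_*Z^a_k(f)$ in $L^1$ as $n\to\infty$. Let $k\to\infty$ and then $a\to\infty$. This proves Theorem 1. ∎

## 4. An attraction principle

In this section $0<\alpha\le1$, $\alpha<p$, $\kappa(\alpha)=0$ and $\kappa'(\alpha)\le0$. We take $\theta=\alpha$, so that $V_n=-\alpha X_n$.

**Proposition 4.1.** *Suppose $\alpha=1$ or $\omega$ is non-lattice. Let $N_n$ be stationary random measures of range $R$ such that*

$$\mathbb E\big[1\wedge e^{-v/\alpha}N_n(\square)\big]\le C\ell(v)\qquad\text{for all } v\in\mathbb R \text{ and all } n.\tag{4.1}$$

*If $T^nN_n\to M$ in law along a subsequence, then $M$ satisfies (1.1) for some $c\in[0,\infty)$.*

*Proof.* It suffices to treat nonzero $f\ge0$ that are finite linear combinations of indicators of disjoint cubes. The limit $M$ is stationary, so it a.s. does not charge their boundaries. Let $\Lambda$ contain a neighbourhood of the support of $f$, and fix $a$. Since $\mathbf E[(1+S_j^+)^\iota;E_j]\le C$, Lemma 2.3 gives

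$$b^{nd}\,\mathbb E[\ell(\underline V_n);E_{n-r},\ r_n=r]\le Ce^{-cr}.\tag{4.2}$$

**Step 1: independent blocks.** Fix an integer $L$. Let $w$ be uniform on $[0,L+R)^d$ and independent of everything else. A *block* is a cube $x+b^{-n}[0,L)^d$, with $x\in b^{-n}(w+(L+R)\mathbb Z^d)$, that lies in one of the cubes where $f$ is a positive constant. Sums and products over $x$ run over the blocks.

The rest of the support of $f$ is covered by $(C/L+o(1))b^{nd}$ cubes of side $b^{-n}$. By (4.1) and (4.2), deleting it changes $\mathbb Ee^{-T^nN_n(f)}$ by at most $\mathbb P(\Omega_a^c)+C/L+o(1)$. Here $C$ is independent of $L$.

For a function $u$ on $[0,L)^d$ define

$$\Phi_n(u)=\mathbb E\Big[1-\exp\Big(-\int_{[0,L)^d}e^{u}\,dN_n\Big)\Big].$$

This functional is nondecreasing, and it satisfies

$$\Phi_n(u+t)\le e^t\Phi_n(u)\quad(t\ge0),\qquad\Phi_n(u)\le CL^d\ell(-\alpha\sup u).\tag{4.3}$$

Put $A(x)=\Phi_n(\log f(x)+X_n(x+b^{-n}\cdot))$. Given $\mathcal F_n$ and $w$, the block masses are independent, and their joint Laplace transform is $\prod_x(1-A(x))$. By Lemma 2.4, $\max_xA(x)\to0$ in probability. So we may replace the product by $\exp(-\sum_xA(x))$.

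**Step 2: freezing the coarse layers on each block.** Use the notation of §2.2 with $\rho=L\sqrt d+1$. For fixed $r$, let $Y_x=(X_n-X_{n-r})(x+b^{-n}\cdot)$. Its law does not depend on $n$ or $x$. Define

$$A'(x)=1_{E_{n-r}(x)}\Phi_n\big(\log f(x)+X_{n-r}(x)+Y_x\big),\qquad A''(x)=A'(x)1_{\{r_n\le r,\ U_{n,r}\ge-K\}}.$$

Both $A$ and $A'$ are at most $CL^d\ell(\underline V_n)$. On $E_{n-r}\cap\{r_n\le r\}$ they agree up to a factor $e^{\pm1/(\alpha r)}$, by (2.6) and (4.3). So (4.2) gives

$$\mathbb E\Big[\sum_x|A-A'|;\Omega_a\Big]\le \frac{C_L}r,\qquad
\mathbb E\sum_x(A'-A'')\le \frac{C_L}r+C_{L,r}\,\mathbb E[\ell(U_{n,r});U_{n,r}<-K].\tag{4.4}$$

The last expectation does not depend on $n$, and it tends to $0$ as $K\to\infty$.

**Step 3: averaging.** Suppose $A''(x)>0$. By (2.6), the barrier at $-a-1$ is respected up to time $n-r$ on the whole block. Therefore

$$A''(x)\le C_{L,K}\,\ell(V_{n-r}(x))\le C_{L,K,r}\,Z^{a+1}_{n-r}\big(x+b^{-n}[0,L)^d\big).$$

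For each $w$ and all large $n$, Lemma 3.2 thus applies to $\sum_xA''(x)\delta_x$. Using (4.4) and letting $K\to\infty$, we get

$$\limsup_{k\to\infty}\limsup_{n\to\infty}\ \mathbb E\Big|\sum_xA'(x)-\sum_x\mathbb E[A'(x)\mid\mathcal F_k,w]\Big|\le C_L/r.\tag{4.5}$$

**Step 4: the conditional mean.** Let $G_n(v)=e^v\,\mathbb E\,\Phi_n(-v/\alpha+Y_0)$. This function does not depend on $f$, $a$ or $k$. By (4.3) it satisfies the hypotheses of Lemma 2.2; in particular it is nondecreasing when $\alpha=1$. Let $\lambda_n$ be the sequence given by that lemma.

For a fixed point $x$, the change of measure gives

$$b^{(n-r)d}\,\mathbb E[A'(x)\mid\mathcal F_k]=f(x)^\alpha\, b^{kd}e^{-V_k(x)}\,\mathbf E^x\big[G_n(S_{n-r}-\alpha\log f(x))1_{E_{n-r}}\mid\mathcal F_k\big].$$

The right side is at most $Cz_k(x)$. By Lemma 2.2 and dominated convergence, it equals $\lambda_nf(x)^\alpha z_k(x)+o(1)$ in $L^1$. The error is uniform in $x$, by stationarity and because $f$ takes finitely many values.

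Uniformly shifted Riemann sums of an integrable function converge in $L^1$ to its integral, as one sees by approximating with continuous functions. Hence, in $L^1$,

$$\sum_x\mathbb E[A'(x)\mid\mathcal F_k,w]-c_nZ^a_k(f^\alpha)\to0,\qquad c_n=b^{rd}(L+R)^{-d}\lambda_n.$$

**Step 5: conclusion.** Let $c(L,r)$ be a limit point of $c_n$ along the given subsequence. It does not depend on $f$ or $a$. Let $k\to\infty$, and recall that $Z^a=\mu_\alpha$ on $\Lambda$ when $\Omega_a$ holds. We obtain

$$\big|\mathbb Ee^{-M(f)}-\mathbb Ee^{-c(L,r)\mu_\alpha(f^\alpha)}\big|\le2\,\mathbb P(\Omega_a^c)+C/L+C_L/r.$$

Take a limit point of $c(L,r)$ in $[0,\infty]$ as $r\to\infty$, and then a limit point $c$ of these as $L\to\infty$. Finally let $a\to\infty$. This gives (1.1). Since $M(f)<\infty$ and $\mu_\alpha(f^\alpha)>0$ a.s., we have $c<\infty$. ∎

## 5. Proof of Theorem 2

The converse statement follows from (3.3) with $k=1$, since $\mu_\alpha$ is stationary and of finite range.

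Now let $M$ be a solution as in the theorem, of range $R$. For a ball $B$ we have $\mathbb P(M(B)=0)=\mathbb P(M(b^nB)=0)$. This tends to $0$ by stationarity and finite range. So $M$ has full support a.s.

### 5.1 The weight field

**Lemma 5.1.** *The field $\omega$ has finite range.*

*Proof.* Choose $n$ so that $b^n\square$ contains eight unit cubes at mutual distance at least $R$. Choose $K>0$ with $\mathbb P(\inf_\square X_n\ge-K)\ge1/2$. For large $t$, the tail $\pi(t)=\mathbb P(M(\square)>t)$ then satisfies

$$\pi(t)\ge\tfrac12\big(1-(1-\pi(e^Kt))^8\big)\ge2\pi(e^Kt).$$

So $M(\square)$ has a moment of some positive order.

For points $x_1,\dots,x_m$ and small $s_i\ge0$, the star equation, (H) and dominated convergence now give

$$\mathbb E\exp\Big(\sum_is_i\omega(x_i)\Big)=\lim_{\delta\to0}\frac{\mathbb E\prod_iM(B(x_i,\delta))^{s_i}}{\mathbb E\prod_iM(B(bx_i,b\delta))^{s_i}}.$$

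Suppose the points form two groups at distance greater than $R$. Then the numerator and the denominator both factorise for small $\delta$. So the Laplace transform on the left factorises on an open set, and the two groups of values of $\omega$ are independent. ∎

From now on $R$ is a common range for $M$ and $\omega$.

**Lemma 5.2.** *The function $\kappa$ has a zero in $(0,1]$.*

*Proof.* Suppose $\kappa>0$ on $[0,1]$. Then there is a subcritical $\theta\le1$ with

$$\kappa(\theta)+(1-\theta)\kappa'(\theta)>0.$$

Indeed, take $\theta=1$ if $1$ is subcritical. Otherwise there is a critical $\theta_c\le1$, with $\kappa'(\theta_c)=\kappa(\theta_c)/\theta_c>0$, and we take $\theta$ slightly below it. With this choice, $X_n(x)+V_n(x)\to\infty$ under $\mathbf P^x$, by the law of large numbers.

For an $n$-cell $Q$ meeting $\square$, let $x_Q=\inf_Qe^{X_n}$. Fix $K$, and call $Q$ *good* if $KW_n(Q)\le1\wedge x_Q$. By (2.5), the oscillation of $X_n$ on the cell containing $x$ is tight under $\mathbf P^x$. With (3.2), this shows that the expected $W_n$-mass of the bad cells tends to $0$.

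Split the cells into boundedly many classes, each consisting of cells at mutual distance at least $Rb^{-n}$. By concavity, $1-\mathbb Ee^{-zM(\square)}\ge c(1\wedge z)$. Hölder's inequality over the classes then gives

$$\mathbb Ee^{-M(2\square)}\le\mathbb E\exp\Big(-c\sum_Q1\wedge x_Q\Big).$$

As $n\to\infty$, the right side has upper limit at most $\mathbb Ee^{-cK\mu_\theta(\square)}$. Letting $K\to\infty$ gives $M(2\square)=\infty$ a.s., a contradiction. ∎

Since $\kappa(0)>0$, the smallest zero $\alpha$ has $\kappa'(\alpha)\le0$. This proves part 1 of the theorem. For the rest of the section take $\theta=\alpha$ and $a=0$.

### 5.2 The tail of a fixed point

For $y\ge1$ let $t_y=\min\{j:S_j\ge y\}$. It is finite $\widehat{\mathbf P}$-a.s., by (3.1).

**Lemma 5.3.** *For every $\rho$ there is $K$ such that, for all $y\ge1$,*

$$\widehat{\mathbf P}^x\big(|V_{t_y}-y|\le K\text{ on }B(x,\rho b^{-t_y})\big)\ge2/3.$$

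*Proof.* For $w\ge0$ let $J(w)=\sum_{i\ge0}\mathbf P(E_i,\ t_y>i,\ S_i\ge y-w)$. We claim that

$$J(w)\le C(1+w)^3\,(1+(y-w)_+)^{-\iota}.$$

In the subcritical case this follows from the renewal bound. In the critical case, optional stopping for $h$ shows that the walk reaches $[y-w,\infty)$ before $\tau$ with probability at most $C/(1+(y-w)_+)$. After that, (2.1) applied to $y-S$ bounds the mean number of visits to $[y-w,y)$ before $t_y$ by $C(1+w)^3$. This proves the claim.

Fix $q\ge1$. Let $\Gamma_i$ be a fixed event applied to the $i$-th layer, rescaled around $x$, and let $\pi=\mathbf P(\Gamma_i)$. Put $\Delta_i=\sum_{l=i}^{i+q-1}|v_l(x)|$. On $\{t_y=i+q-1\}$ we have $S_{i-1}\ge y-\Delta_i$ and $S_{t_y}\le y+\Delta_i$. Under $\mathbf P$ the pair $(\Gamma_i,\Delta_i)$ is independent of $\mathcal F_{i-1}$. Hence

$$
\begin{aligned}
\sum_{i\ge1}\widehat{\mathbf P}(t_y=i+q-1,\ \Gamma_i)&\le C\,\mathbf E\big[(1+y+\Delta_1)^\iota J(\Delta_1);\Gamma_1\big]\\
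&\le C\,\mathbf E\big[(1+\Delta_1)^4;\Gamma_1\big]\le Cq^4\pi^{1/2}.
\end{aligned}
$$

Apply this with $\Gamma_i=\{o_{i+q-1,q}>K'q^{-2}\}$ for each $q$, and with $\Gamma_i=\{v_i(x)>K'\}$ for $q=1$. By (2.5) and dominated convergence, the sum of all these bounds tends to $0$ as $K'\to\infty$, uniformly in $y$. Off these events, $|V_{t_y}-y|\le3K'$ on the ball. ∎

**Proposition 5.4.** *We have $\mathbb E[1\wedge e^{-y/\alpha}M(\square)]\le C\ell(y)$ for all $y\in\mathbb R$.*

*Proof.* Only large $y$ matter. Let $\rho=(R+3\sqrt d)/(1-1/b)$, and take $K$ from Lemma 5.3 for the radius $\rho+\sqrt d$.

Consider pairs $(j,x)$ with $1\le j\le n$ and $x\in b^{-j}\mathbb Z^d\cap\square$. Write

$$Q_{j,x}=x+b^{-j}\square,\qquad B_{j,x}=B(x,\rho b^{-j}).$$

Call $(j,x)$ a *site* if $|V_j-y|\le K$ on $B_{j,x}$. Let $\mathcal U\subset\square$ be the set covered by the cells of the sites, and put $z=\mathbb EZ_n(\square)=h_0(0)$. By Lemma 5.3, we can fix $n=n(y)$ so large that $\mathbb EZ_n(\mathcal U)\ge z/2$.

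**The selection.** Put $N=\lfloor\varepsilon/\ell(y)\rfloor$, with $\varepsilon$ chosen below. Go through the pairs in order of increasing $j$, in a fixed order for each $j$.

* Skip $(j,x)$ if $|x-x'|<(\rho-\sqrt d)b^{-j'}$ for some pair $(j',x')$ already selected.
* Otherwise test whether $(j,x)$ is a site, and select it if so.
* Stop once $N$ pairs have been selected.

Let $\mathcal G$ be the set of selected pairs.

**The selection reaches size $N$ with probability bounded below.** If $|\mathcal G|<N$, the balls $B_{j,x}$ with $(j,x)\in\mathcal G$ cover $\mathcal U$. The event $\{(j,x)\in\mathcal G\}$ belongs to $\mathcal F_j$, and on it $Z_j(B_{j,x})\le C\ell(y)$. By the martingale property,

$$\mathbb E[Z_n(\mathcal U);|\mathcal G|<N]\le\mathbb E\sum_{(j,x)\in\mathcal G}Z_j(B_{j,x})\le CN\ell(y)\le C\varepsilon.$$

Choose $\varepsilon$ with $C\varepsilon\le z/4$. Then $\mathbb E[Z_n(\square);|\mathcal G|=N]\ge z/4$. Uniform integrability gives

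$$\mathbb P(|\mathcal G|=N)\ge c_0>0,\tag{5.1}$$

with $c_0$ independent of $y$.

**The selected cells carry independent copies of $M$.** Realise $M$ as $T^nM'$, where $M'$ is a copy of $M$ independent of the layers. Define

$$M^{(j)}(f)=M'\big((fe^{X_n-X_j})(b^{-n}\cdot)\big).$$

Then $M=e^{X_j}M^{(j)}$, and $M^{(j)}(Q_{j,x})$ has the law of $M(\square)$. It depends only on the layers $i>j$ on $Q_{j,x}$ and on $M'$ on $b^nQ_{j,x}$.

Fix a possible value $G$ of $\mathcal G$. The event $\{\mathcal G=G\}$ is determined by the outcomes of a deterministic list of tests. Let $(j',x')\in G$. Any tested pair $(j,x)$ with $j>j'$ satisfies

$$\operatorname{dist}(B_{j,x},Q_{j',x'})\ge(\rho-2\sqrt d-\rho/b)\,b^{-j'}\ge Rb^{-j'}.$$

Tests with $j\le j'$ do not involve the layers $i>j'$. Also, any cell of $G$ selected after $(j',x')$ is at distance at least $(\rho-3\sqrt d)b^{-j'}\ge Rb^{-j'}$ from $Q_{j',x'}$.

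So in each layer $i$, the tested region and the cells of $G$ of generation less than $i$ are mutually separated by the range of that layer. The cells are likewise separated for $M'$. It follows that, given $\mathcal G=G$, the variables $M^{(j)}(Q_{j,x})$ with $(j,x)\in G$ are independent copies of $M(\square)$.

**Conclusion.** The selected cells are disjoint subsets of $2\square$, and $e^{X_j}\ge e^{-(y+K)/\alpha}$ on each of them. Therefore

$$\mathbb E\big[\exp(-e^{K/\alpha}M(2\square));\ |\mathcal G|=N\big]\le\Big(\mathbb E\exp\big(-e^{-y/\alpha}M(\square)\big)\Big)^N.$$

The variable $M(2\square)$ is finite and its law does not depend on $y$. By (5.1), the left side is thus bounded below by a positive constant. Hence

$$1-\mathbb E\exp\big(-e^{-y/\alpha}M(\square)\big)\le C/N\le C\ell(y).\qquad∎$$

Now apply Proposition 4.1 with $N_n=M$. It gives (1.1), and $c>0$ because $M$ is nonzero. This proves Theorem 2. ∎

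## 6. Proof of Theorem 3

Here $\theta$ is critical. Put $m_n=\frac32\log n$, so that $M_n(dx)=b^{nd}e^{-\beta(V_n(x)-m_n)}dx$.

### 6.1 Subsequential limits

For $K\ge\sup_n(m_n-n^\zeta)$ define

$$g_j=m_n-K-(n-j)^\zeta,\qquad H_j(x)=E_j(x)\cap\{V_i(x)\ge g_i\ \forall i\le j\},\qquad\xi_n=1_{H_n}M_n.$$

In this subsection constants do not depend on $a$ or $K$. Since $0\le g_j-g_i\le(j-i)^\zeta$ for $i\le j$, Lemma 2.1 gives, for every $\delta>0$,

$$\mathbf E[e^{-\delta(S_j-g_j)};H_j]\le C_\delta(1+a)(1+j)^{-3/2}.\tag{6.1}$$

Argue as in Lemma 2.4, with $\chi(v)=e^{-(1+\delta)(v-g_j)}$. The probability that $\Omega_a$ holds and the barrier $g$ is first crossed on $\Lambda$ at time $j$ is at most

$$Ce^{g_j}\sum_{r=1}^je^{-cr+\delta r^\zeta}\frac{1+a}{(1+j-r)^{3/2}}\le C(1+a)e^{-K}(n/j)^{3/2}e^{-(n-j)^\zeta}.$$

Sum over $j$, using $n/j\le1+n-j$. This gives

$$\mathbb P(M_n\ne\xi_n\text{ on }\Lambda)\le C(1+a)(e^{-a}+e^{-K}).\tag{6.2}$$

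Define the finite measure

$$\mathbb Q^x_n[\,\cdot\,]=n^{3/2}\,\mathbf E^x\big[e^{-(\beta-1)(S_n-m_n)}1_{H_n}\,\cdot\,\big].$$

Then $\mathbb E\int F(x)\,\xi_n(dx)=\int\mathbb Q_n^x[F(x)]\,dx$ for random $F\ge0$. By (6.1), $\mathbb E\xi_n(\Lambda)\le C(1+a)e^{(\beta-1)K}$. Combine this with (6.2), taking $a=K=v$ when $v$ is large. We obtain

$$\mathbb E[1\wedge e^{-\beta v}M_n(\Lambda)]\le C\ell(v)\qquad(v\in\mathbb R,\ n\ge1).\tag{6.3}$$

In particular $(M_n)$ is tight.

Let $T'$ be the transform with weight field $\beta(\theta\omega-\kappa(\theta))$. For this field, $1/\beta$ is a critical zero of its function $\kappa$, and the associated chaos is $\mu_\theta$. With $k=\lfloor n/2\rfloor$ we have

$$M_n\overset{\rm law}=(T')^k\big(e^{\beta(m_n-m_{n-k})}M_{n-k}\big).$$

By (6.3) and Proposition 4.1, every subsequential limit of $M_n$ has the asserted form, with some $c\in[0,\infty)$. It remains to show that **$\mathbb Ee^{-M_n(\square)}$ converges to a limit less than $1$**. That makes $c$ unique and positive.

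### 6.2 Localisation

Fix $a$ and $K$; constants may now depend on them. Write $\mathbb Q=\mathbb Q^x_n$. If an event $\Gamma$ depends only on the first $l$ and the last $l$ layers, then

$$\mathbb Q(\Gamma)\le Cl^4\,\mathbf P(\Gamma)^{1/2}.\tag{6.4}$$

For $l>n/4$ this holds because the density of $\mathbb Q$ is at most $Cn^{3/2}$. For $l\le n/4$, condition on those layers and apply Lemma 2.1 to the middle of the walk. The conditional mean of the density is then at most $C(1+|S_l|)(l+|S_n-S_{n-l}|)^3$. Cauchy–Schwarz gives (6.4).

For $1\le j<n$ put $l=j\wedge(n-j)$ and

$$\mathcal B_j=\{S_j\le2l^\zeta+m_n1_{\{j>n/2\}}\}.$$

With $O_j$ defined with radius parameter $bR$, we claim that

$$\mathbb Q(\mathcal B_j)+\mathbb Q(O_j>1+l^\zeta)\le Cl^{-5/4}.\tag{6.5}$$

For the first term, use the Markov property at time $j$.

* If $j\le n/2$, the first $j$ steps contribute $Cl^{2\zeta-3/2}$, by (2.1). The remaining steps, including the factor $n^{3/2}$, contribute $Cl^\zeta$, by Lemma 2.1.
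* If $j>n/2$, then $S_j-g_j\le K+3l^\zeta$ on $\mathcal B_j$. So the first $j$ steps, including the factor $n^{3/2}$, contribute $Cl^{3\zeta}$. Afterwards the walk stays above $g_j$. By (2.1) this contributes at most $C\sum_{t\ge0}e^{-(\beta-1)t}\,l^\zeta(t+l^\zeta)^2l^{-3/2}\le Cl^{3\zeta-3/2}$.

Since $6\zeta=1/4$, this bounds the first term.

For the second term, recall that $\mathbf P(O_j>t)\le Ce^{-t}$. If $j\le n/2$, apply (6.4) directly. If $j>n/2$, apply (6.4) to the part of $O_j$ that comes from the layers in $(j-l,j]$. The earlier layers contribute at most $1$ unless $r_j>l$. By (2.5) and (6.4), $\mathbb Q(r_j>l)\le C\sum_{q>l}q^4e^{-cq}$. This proves (6.5).

Under $\mathbb Q$, the layers $i>j$ on $\mathcal A_j$ keep their original law. They are independent of $\mathcal F_j$ and of the walk $S$. So scaling and (6.3) give

$$\mathbb Q[1\wedge M_n(\mathcal A_j)]\le\mathbb Q\big[1\wedge C\ell(S_j-O_j-m_n+m_{n-j})\big]\le Cl^{-5/4}.$$

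The last step holds because the argument of $\ell$ is at least $l^\zeta-C$ off the events in (6.5). Summing over $j$, for large fixed $k,r$ and large $n$,

$$\mathbb Q\big[1\wedge M_n\big(B(x,2Rb^{-k})\setminus B(x,Rb^{r-n})\big)\big]\le C(k^{-1/4}+r^{-1/4}).\tag{6.6}$$

To describe the inner ball, define

$$\Xi(x)=b^{nd}\int_{B(x,Rb^{r-n})}\exp\Big(-\beta\sum_{i=n-2r+1}^n\big(v_i(y)-v_i(x)\big)\Big)dy,\qquad Y(x)=e^{-\beta(V_n(x)-m_n)}\,\Xi(x).$$

The joint $\mathbf P^x$-law of $\Xi(x)$ and the last $2r$ steps of $S$ does not depend on $n$. By (2.5), (2.6) and (6.4),

$$e^{-\beta/r}\,Y(x)\le M_n(B(x,Rb^{r-n}))\le e^{\beta/r}\,Y(x)\tag{6.7}$$

off the event $\{r_{n-r}>r\}$, which has $\mathbb Q$-measure at most $Ce^{-cr}$.

**No subsequential limit is zero.** By (2.3), the total mass of $\mathbb Q$ is bounded below for large $n$. Fix $k$ and $r$ so that the errors in (6.6) and (6.7) add up to less than half of that lower bound. On $H_n$ we have $Y\le e^{\beta K}\Xi$, and $\Xi$ is tight under $\mathbb Q$ by (6.4).

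Hence there is $L$ with $\mathbb Q(M_n(B(x,Rb^{-k}))\le L)\ge c>0$ for large $n$. The variable

$$M_n\big(\{x\in\square:M_n(B(x,Rb^{-k}))\le L\}\big)$$

therefore has mean at least $c$. Covering $\square$ by small cubes shows that it is bounded by a constant independent of $n$. It is also at most $M_n(\square)$. Thus $\limsup_n\mathbb Ee^{-M_n(\square)}<1$.

### 6.3 Convergence

Let $\xi_n'$ be the restriction of $\xi_n$ to the points $x$ with $V_j(x)\ge m_n$ for all $n/2<j\le n-2r$. By (6.5), $\mathbb E(\xi_n-\xi_n')(\square)\le Cr^{-1/4}$. For $0\le s\le1$ put

$$u_n(s)=\mathbb E[e^{-sM_n(\square)}\mid\mathcal F_k],\qquad I_n(s)=\mathbb E\Big[\int_\square e^{-sY(x)}\xi_n'(dx)\ \Big|\ \mathcal F_k\Big].$$

We compare $-u_n'(s)=\mathbb E[M_n(\square)e^{-sM_n(\square)}\mid\mathcal F_k]$ with $I_n(s)u_n(s)$ in three steps.

1. Replace the prefactor $M_n(\square)$ by $\int_\square\xi_n'(dx)$. The error, integrated over $s$, has mean at most $\mathbb P(M_n\ne\xi_n\text{ on }\square)+Cr^{-1/4}$.

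2. Write $M_n(\square)=M^{\rm near}_x+M_x^{\rm far}$, where $M_x^{\rm near}=M_n(\square\cap B(x,2Rb^{-k}))$. In the exponent, replace $M_x^{\rm near}$ by $Y(x)$. By (6.6) and (6.7), the mean error is at most $C(k^{-1/4}+r^{-1/4})+o(1)$. The $o(1)$ accounts for points within $Rb^{r-n}$ of $\partial\square$.

3. Given $\mathcal F_k$, the variable $M_x^{\rm far}$ is independent of $Y(x)$ and of the density of $\xi_n'$ at $x$, so the expectation factorises. By (6.3), for $n\ge2k$,
$$0\le\mathbb E[e^{-sM_x^{\rm far}}\mid\mathcal F_k]-u_n(s)\le C\ell(\inf\nolimits_\square V_k).$$
The resulting error is at most $C\ell(\inf_\square V_k)\,\mathbb E[\xi_n(\square)\mid\mathcal F_k]$. The last factor has bounded mean. So by Lemma 2.4 the error tends to $0$ in probability as $k\to\infty$, uniformly in $n$.

Since $I_n\ge0$ and $u_n(0)=1$, an integrating factor gives

$$\Big|u_n(1)-e^{-\int_0^1I_n}\Big|\le\int_0^1|u_n'+I_nu_n|\,ds.$$

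The left side is also at most $1$. It follows that

$$\limsup_n\Big|\mathbb Ee^{-M_n(\square)}-\mathbb Ee^{-\int_0^1I_n}\Big|\tag{6.8}$$

can be made arbitrarily small: first take $a=K$ large in (6.2), and then take $k$ and $r$ large.

It remains to show that $I_n(s)$ converges when these parameters are fixed. Put $N=n-k-2r$. For large $n$,

$$I_n(s)=\int_\square1_{E_k(x)}J_n(V_k(x))\,W_k(dx),$$

where

$$J_n(u)=n^{3/2}\,\mathbf E_u\Big[F(S_N-m_n);\ \min_{i\le N}S_i\ge-a,\ \min_{n/2-k<i\le N}S_i\ge m_n\Big].$$

The function $F$ integrates out the last $2r$ layers:

$$F(v)=\mathbf E\Big[e^{-(\beta-1)(v+S_{2r})}\exp\big(-se^{-\beta(v+S_{2r})}\Xi\big);\ v+S_i\ge-K-(2r-i)^\zeta\ \ \forall i\le2r\Big].$$

It does not depend on $n$ and is continuous off a countable set. It satisfies $F(v)\le Ce^{-cv}$, because $S_{2r}$ has exponential moments. So Lemma 2.1 gives $J_n(u)\le C(1+a+u)$, uniformly in $s$ and in large $n$.

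Fix $u\ge-a$, and decompose $J_n(u)$ according to the first time $j$ at which the walk attains its minimum. For large $n$ we have $j\le n/2-k$. For fixed $j$, the corresponding term converges by (2.3), applied with $y=m_n-S_j\in[m_n-u,m_n+a]$. By (2.1) and Lemma 2.1, that term is at most $C_u(1+j)^{-3/2}$. Hence $J_n(u)$ converges.

By dominated convergence, $\mathbb Ee^{-\int_0^1I_n}$ converges. Then (6.8) shows that $\mathbb Ee^{-M_n(\square)}$ is a Cauchy sequence. This proves Theorem 3. ∎

## 7. Proof of Corollary 4

Let $\Pi$ be the independently scattered noise of [6] on the upper half-plane, with intensity $y^{-2}dx\,dy$. Let

$$\mathcal C(x)=\{(x',y):-y/2<x'-x\le y/2\}.$$

Then $\Pi_t(x)=\Pi_0(x)+\Pi(\mathcal C(x)\cap\{e^{-t}\le y<1\})$. The process $\Pi_0$ is càdlàg and independent of the second term.

For any $b>1$ put

$$\omega(x)=\Pi(\mathcal C(x)\cap\{1/b\le y<1\})-\log b.$$

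This field is stationary and of finite range, and $\kappa=\varphi\log b$. By scale invariance of the intensity, we can take

$$\nu_{n\log b}(dx)=e^{\Pi_0(x)}\,b^ne^{X_n(x)}dx.$$

To check (H), let $0\le x\le1/b$. Within the strip $\{1/b\le y<1\}$, the cone $\mathcal C(x)$ is the disjoint union of

$$\mathcal C(0)\cap\mathcal C(1/b),\qquad\mathcal C(x)\setminus\mathcal C(0),\qquad\mathcal C(x)\setminus\mathcal C(1/b).$$

So $\omega(x)$ is a sum of three independent terms: a random variable, a Lévy process at time $x$, and a Lévy process at time $1/b-x$. Doob's inequality gives the first condition in (H) whenever $\varphi(p)<\infty$. The second holds with $\eta_0=1/2$, by separating the jumps larger than $1$. In part 2 we can take $p=1$, since $\theta<1$.

Now condition on $\Pi_0$. It is bounded and has countably many discontinuities, which the stationary limit measures a.s. do not charge. Theorem 1 with $\theta=1$ gives part 1 along the times $t=n\log b$. Here we use that $W_n\to0$ and that $\sigma^2=\varphi''(1)\log b$. Theorem 3 with $\beta=1/\theta$ gives part 2 along the same times. We take $b=e$ to identify the limits.

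To pass to all $t$, use the Croft–Kingman lemma [18]: if $g$ is continuous on $(0,\infty)$ and $g(n\delta)$ converges for every $\delta>0$, then $g(t)$ converges as $t\to\infty$. In part 1, apply it to

$$g(t)=\mathbb E\Big[1\wedge\big|\sqrt t\,\nu_t(f)-\sqrt{2/(\pi\varphi''(1))}\,\widetilde\nu(f)\big|\Big].$$

In part 2, apply it to the Laplace functional of the normalised measure. Both functions are continuous, because $t\mapsto\nu_t(f)$ is continuous in $L^1$. Both converge along every progression $n\log b$, by the previous paragraph. ∎
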